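\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{alg}{The Weighted Book Algorithm}

\newcommand\N{\mathbb{N}}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Alternating books and diagonal Ramsey}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the diagonal Ramsey numbers satisfy
$$R(k) \le 3.31^k$$
for all large $k$. The best previous bound, due to Chen, Fan and Wang, was $3.4451^k$. The improvement comes from running a book algorithm alternately in the two colours, with the book found in each run supplying the vertices for the next.
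\end{abstract}

\maketitle

\section{Introduction}

Let $R(k,\ell)$ denote the least $n$ for which the edges of $K_n$ cannot be coloured red and blue without creating a red $K_k$ or a blue $K_\ell$, and write $R(k) = R(k,k)$. These numbers exist by a theorem of Ramsey~\cite{R30}. In 1935 Erd\H{o}s and Szekeres~\cite{ESz} obtained the estimate
\begin{equation}\label{eq:ESz}
R(k+1,\ell+1) \le \binom{k+\ell}{\ell},
\end{equation}
which gives $R(k) \le 4^k$, and in 1947 Erd\H{o}s~\cite{E47} used a random colouring to show that $R(k) \ge 2^{k/2}$. Thomason~\cite{T88}, Conlon~\cite{C09} and Sah~\cite{S23} saved successively larger subexponential factors in the upper bound. The base $4$ was first lowered in 2023, by Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS}, whose Book Algorithm gave $R(k) \le (4 - 2^{-7})^k$ for large $k$. A different proof of an exponential saving, valid for any number of colours, was later found by Balister, Bollob\'as, Campos, Griffiths, Hurley, Morris, Sahasrabudhe and Tiba~\cite{BBC}.

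The base has since been reduced several times. Gupta, Ndiaye, Norin and Wei~\cite{GNNW} recast the algorithm as an induction and reached $3.8$, and Lu and Wang~\cite{LW} reached $3.69507$. According to~\cite{CFW}, the base $3.4986238$ was then obtained by Zhao, Booth-Clibborn and Schwahn, and this was followed by online announcements of the bases $3.49135655$ and $3.4826256$.\footnote{We know of these three results only through the account in~\cite{CFW}.} The strongest bound of which we are aware is
$$R(k) \le 3.4451^k,$$
for which Chen, Fan and Wang~\cite{CFW} very recently gave a computer-assisted proof.

Our main result is the following further exponential improvement.

\begin{theorem}\label{thm:diagonal}
If $k \in \N$ is sufficiently large, then
$$R(k) \le 3.31^k.$$
\end{theorem}

The proof is self-contained. Its numerical part consists of evaluating two explicit functions at $31$ points, which can be done on a pocket calculator, and five of these points are already enough to give $R(k) \le 3.4^k$ (see Section~\ref{sec:warmup}). To get from $3.4$ to $3.31$ we will use the following off-diagonal estimate, which is proved by the same method.

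\begin{theorem}\label{thm:off}
There is a constant $C$ such that
$$R(k,\ell) \le C e^{0.344k + \ell}$$
for all $k,\ell \in \N$.
\end{theorem}

For instance, when $\ell = k/2$ and $k$ is large this is at most $2.33^k$, whereas~\eqref{eq:ESz} gives roughly $2.60^k$ and the main theorem of~\cite{GNNW} gives roughly $2.43^k$.

As in~\cite{CGMS}, the basic objects are books. A \emph{red book} is a pair $(A,T)$, where $A$ is a red clique and all edges between $A$ and $T$ are red. A book algorithm starts from two sets $X$ and $Y$ with many red edges between them, and returns a red book with $A \subset X$ and $T \subset Y$. In~\cite{CGMS,GNNW,LW,CFW} one then applies an off-diagonal Ramsey bound inside $T$.

Our new idea is to put $T$ to a different use. Since $T$ has no large red clique, it is a very good choice for the set $X$ in a second run of the algorithm, this time in \emph{blue}, and in that run we may take $Y$ to be the \emph{entire} vertex set once more. The resulting blue book can in turn be fed to a red run, and so on. If the number of vertices is too large then the books improve in every round, which is impossible.

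The closest precedent for this step is the `retained-set descent' of Lu and Wang~\cite{LW}, also used in~\cite{CFW}. They observed that a minimum degree condition into $Y$ is inherited by every subset of $X$, and used this to take blue Erd\H{o}s--Szekeres steps in $X$ before starting the algorithm. Keeping a separate set $Y$ for each colour is a feature of~\cite{BBC}, where the books of the different colours are grown simultaneously. The version of the book algorithm that we use is essentially that of~\cite{CFW}, and the use of a linear off-diagonal bound in its own proof (in Section~\ref{sec:off}) is adapted from the iteration in~\cite{GNNW}.

\section{An outline of the proof}\label{sec:outline}

We begin by fixing some notation. All sets of vertices lie in a finite complete graph whose edges are coloured red and blue, and logarithms are natural, with $0 \log 0 = 0$. The red neighbourhood of a vertex $v$ is $N_R(v)$, and $\omega_R(S)$ is the size of the largest red clique in $S$. For non-empty sets $X$ and $Y$, which are allowed to intersect, put
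$$d_R(X,Y) = \frac{1}{|X||Y|} \sum_{x \in X} |N_R(x) \cap Y|.$$
We define $N_B$, $\omega_B$ and $d_B$ in the same way. The rest of this section is informal.

\subsection{A single run}

Suppose that there is no monochromatic $K_k$, and that each of the $n$ vertices has about $n/2$ neighbours in each colour. A red run repeatedly picks a vertex $v \in X$. It either adds $v$ to a red clique $A$, restricting both $X$ and $Y$ to $N_R(v)$, or adds $v$ to a blue clique, restricting only $X$ to $N_B(v)$. Imagine that we can always make one of these moves while losing a factor of at most $e^L$ in the product $|X||Y|$. There are at most $\omega_B(X)$ moves of the second kind, so when $X$ runs out we are left with a red book $(A,T)$ such that
\begin{equation}\label{eq:outline}
\log |T| + L|A| \ge \log |Y| + \log |X| - L \cdot \omega_B(X) - O(1),
\end{equation}
where $X$ and $Y$ now denote the initial sets. If the red density between $X$ and $Y$ never fell below $1/2$, then we could take $e^L = 3$, by making the blue move whenever at least a third of $X$ lies in $N_B(v)$. In reality the density has to be protected, and we will only obtain~\eqref{eq:outline} with $e^L$ a little larger than $3.3$.

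\subsection{Alternating the colours}

Take $Y$ to be the whole vertex set. Then \emph{every} set $X$ has red density about $1/2$ to $Y$, and since $\omega_R(T) \le k - |A|$, we can rewrite~\eqref{eq:outline} as
$$\log |T| - L \cdot \omega_R(T) \ge \big( \log |X| - L \cdot \omega_B(X) \big) + \big( \log n - Lk \big) - O(1).$$
The same is true with the colours exchanged. Now choose a set $X$ and a colour $\chi$ to maximise $\log |X| - L \cdot \omega_\chi(X)$. The set $T$ cannot do better than $X$, and so $\log n \le Lk + O(1)$.

\subsection{Other densities}

We can make the colouring nearly regular at the cost of a constant factor in $n$, but we cannot prescribe its red density $p$. When $p > 1/2$ red runs are cheaper and blue runs are more expensive, and we balance the two by tracking $|X|^w|Y|$, with a different exponent $w$ for each colour. The resulting bound slowly deteriorates as $p$ grows. However, the red books become larger, and for $p \ge 0.522$ they will be large enough to contradict Theorem~\ref{thm:off}.

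\subsection{Organisation of the paper}

Section~\ref{sec:book} contains the precise form of~\eqref{eq:outline}, and Section~\ref{sec:alternation} the alternation argument. As a warm-up, we obtain the base $3.4$ in Section~\ref{sec:warmup}. Theorems~\ref{thm:off} and~\ref{thm:diagonal} are proved in Sections~\ref{sec:off} and~\ref{sec:final} respectively, using parameters that are listed in Appendix~\ref{app:table}.

\section{The Weighted Book Algorithm}\label{sec:book}

The aim of this section is to prove Lemma~\ref{lem:book}, below, which records the outcome of a single run. The lemma is a variant of~\cite[Claims~2.1 and~2.2]{CFW}, which develop~\cite[Section~3]{GNNW} and~\cite[Section~2]{LW}. In particular, the score that we use is a simplified form of the one in~\cite{CFW}, and the matrix $W$ below also comes from that paper. We give a complete proof, since we need different hypotheses and must allow $X$ and $Y$ to intersect.

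For $p,\theta \in (0,1)$, define
\begin{equation}\label{def:kappa}
\kappa(p,\theta) = \big( p + \theta(1-p) \big) \log\bigg( 1 - \theta + \frac{\theta}{p} \bigg) + (1-p)(1-\theta) \log(1-\theta).
\end{equation}

\begin{definition}\label{def:admissible}
Let $p \in (0,1)$. A triple $(w,\rho,\sigma)$ of positive reals is \emph{$p$-admissible} if there is some $\theta \in (0,1)$, called a \emph{tilt} for the triple, such that
$$\varphi(\beta) := \theta(1-\beta)\big( \rho + \log p + w \log(1-\beta) \big) + \beta \big( w\sigma - \kappa(p,\theta) + w \log \beta \big) > 0$$
for every $\beta \in [0,1]$.
\end{definition}

One should think of $\rho$ and $w\sigma$ as the prices of a red and a blue step.

\begin{lemma}\label{lem:book}
If $(w,\rho,\sigma)$ is $p$-admissible, then there exist $\eps > 0$ and $C > 0$ with the following property. Whenever $d_R(X,Y) \ge p - \eps$, there is a red book $(A,T)$ with $A \subset X$ and $\emptyset \ne T \subset Y$ such that
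$$\log |T| + \rho |A| \ge \log |Y| + w \big( \log |X| - \sigma \cdot \omega_B(X) \big) - C.$$
\end{lemma}

Here $A$ is allowed to be empty.

\subsection{The score of a pair}

Fix a $p$-admissible triple $(w,\rho,\sigma)$ with tilt $\theta$, and let $\delta > 0$ be sufficiently small in terms of $p,w,\rho,\sigma$ and $\theta$. Implicit constants in this subsection depend only on these five numbers. Set $M(x,y) = 1 - p$ if $y \in N_R(x)$, and $M(x,y) = -p$ otherwise. The \emph{score} of $(X,Y)$ is
\begin{equation}\label{def:score}
\Phi(X,Y) = \max_{\xi,\eta} \sum_{x \in X} \sum_{y \in Y} \xi(x)^{1 - w\delta} \, \eta(y)^{1-\delta} \, M(x,y),
\end{equation}
where $\xi$ and $\eta$ range over the measures of total mass at most $1$ on $X$ and $Y$, respectively. The score is non-negative, and is zero if either set is empty. Taking uniform measures shows that
\begin{equation}\label{eq:uniform}
\Phi(X,Y) \ge \big( d_R(X,Y) - p \big) |X|^{w\delta} |Y|^{\delta}.
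\end{equation}

\begin{lemma}\label{lem:step}
If $\Phi(X,Y) \ge 2|Y|^\delta > 0$, then there is a vertex $v \in X$ such that either
\begin{itemize}
\item[$(a)$] $\Phi\big( N_R(v) \cap X, N_R(v) \cap Y \big) \ge e^{-\rho\delta} \, \Phi(X,Y)$, or\smallskip
\item[$(b)$] $\Phi\big( N_B(v) \cap X, Y \big) \ge e^{-w\sigma\delta} \, \Phi(X,Y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Phi = \Phi(X,Y)$, and let $\xi$ and $\eta$ attain the maximum in~\eqref{def:score}. Since $\Phi > 0$, both have total mass $1$. Define
$$W(x,y) = \frac{\xi(x)^{1-w\delta} \, \eta(y)^{1-\delta} \, M(x,y)}{\Phi}.$$
For non-negative functions $f$ on $X$ and $g$ on $Y$, set $W[f,g] = \sum_{x,y} W(x,y) f(x) g(y)$ and
$$\|f\|_\xi = \bigg( \sum_{x \in X} \xi(x) f(x)^{1/(1-w\delta)} \bigg)^{1-w\delta}, \qquad \|g\|_\eta = \bigg( \sum_{y \in Y} \eta(y) g(y)^{1/(1-\delta)} \bigg)^{1-\delta}.$$
If $f$ and $g$ vanish outside $X' \subset X$ and $Y' \subset Y$, respectively, then
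\begin{equation}\label{eq:test}
W[f,g] \le \frac{\Phi(X',Y')}{\Phi} \cdot \|f\|_\xi \, \|g\|_\eta.
\end{equation}
Indeed, both sides are zero if either norm is zero, and otherwise we may use the probability measures $\xi \cdot (f/\|f\|_\xi)^{1/(1-w\delta)}$ and $\eta \cdot (g/\|g\|_\eta)^{1/(1-\delta)}$ in the definition of $\Phi(X',Y')$.

We first collect some properties of $W$. Applying~\eqref{eq:test} with $f = 1 + t \cdot \one_{\{x\}}$ and $g = 1$, we find that $1 + t \sum_y W(x,y) \le \|f\|_\xi$ for all $|t| < 1$, with equality at $t = 0$. The two sides therefore have the same derivative at $t = 0$. Arguing likewise for the columns, we obtain
\begin{equation}\label{eq:marginals}
\sum_{y \in Y} W(x,y) = \xi(x) \qquad \text{and} \qquad \sum_{x \in X} W(x,y) = \eta(y).
\end{equation}
Next, let $m(x) = \sum_y |W(x,y)|$, so that $\xi(x) \le m(x)$. We have $\sum_y \eta(y)^{1-\delta} \le |Y|^\delta \le \Phi/2$, by concavity, and so $m(x) \le \xi(x)^{1-w\delta}/2 \le m(x)^{1-w\delta}/2$. Hence
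\begin{equation}\label{eq:row}
m(x) \le 2^{-1/(w\delta)} \le \delta^2
\end{equation}
for every $x \in X$.

We can now choose the vertex $v$. By~\eqref{eq:marginals}, the sum $\sum_x \xi(x)^{1-w\delta} M(x,y)$ is positive whenever $\eta(y) > 0$. Averaging over $y$ with respect to $\eta$ gives
$$\sum_{x \in X} \xi(x)^{1-w\delta} \Big( \eta\big( N_R(x) \cap Y \big) - p \Big) > 0,$$
so there exists $v \in X$ with $\pi := \eta( N_R(v) \cap Y ) > p$. Set
$$X_R = N_R(v) \cap X, \qquad X_B = N_B(v) \cap X, \qquad Y_R = N_R(v) \cap Y \qquad \text{and} \qquad \beta = \xi(X_B),$$
and define functions on $Y$ by $g_R = \one_{Y_R}/\pi$ and $g_B = 1 - \theta + \theta g_R$. The sets $X_R$, $X_B$ and $\{v\}$ partition $X$, and~\eqref{eq:marginals} gives $W[1,g_R] = 1$ and $W[\one_{X_B},1] = \beta$. By~\eqref{eq:row}, it follows that
\begin{align}
\theta \, W[\one_{X_R},g_R] + W[\one_{X_B},g_B] & = \theta \big( 1 - W[\one_{\{v\}},g_R] \big) + (1-\theta)\beta \nonumber \\
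& \ge \theta(1-\beta) + \beta - \delta^2/p. \label{eq:lower}
\end{align}

To bound the left-hand side from above, note that
$$\|\one_{X_R}\|_\xi \le (1-\beta)^{1-w\delta}, \qquad \|\one_{X_B}\|_\xi = \beta^{1-w\delta} \qquad \text{and} \qquad \|g_R\|_\eta = \pi^{-\delta} \le p^{-\delta}.$$
Moreover, writing $s = 1/(1-\delta)$, we have
$$\|g_B\|_\eta^s = (1-\theta)^s + \pi \Big( \big( 1 - \theta + \theta/\pi \big)^s - (1-\theta)^s \Big).$$
Since $z \mapsto z^s$ is convex, this does not decrease when $\pi$ is replaced by $p$. Making this replacement and expanding about $s = 1$ gives $\|g_B\|_\eta \le e^{\kappa\delta} + O(\delta^2)$, where $\kappa = \kappa(p,\theta)$.

Suppose now that $(a)$ and $(b)$ both fail. Then~\eqref{eq:test} and~\eqref{eq:lower} imply that
$$\theta(1-\beta) + \beta \le \theta (1-\beta)^{1-w\delta} e^{-(\rho + \log p)\delta} + \beta^{1-w\delta} e^{-(w\sigma - \kappa)\delta} + O(\delta^2).$$
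We have $z^{1-w\delta} = z - w\delta z \log z + O(\delta^2)$ uniformly in $z \in [0,1]$, because $\sqrt{z}(\log z)^2$ is bounded on $(0,1]$. The inequality above therefore reduces to $\delta \cdot \varphi(\beta) \le O(\delta^2)$. But $\varphi$ is continuous and positive on $[0,1]$, and does not depend on $\delta$, so this is a contradiction if $\delta$ is sufficiently small.
\end{proof}

\subsection{The algorithm}

To build a book, we apply Lemma~\ref{lem:step} for as long as we can.

\begin{alg}
Start with a pair $(X,Y)$ of positive score, and with $A = B = \emptyset$. While $\Phi(X,Y) \ge 2|Y|^\delta$, let $v$ be the vertex given by Lemma~\ref{lem:step}, and take one of the following steps.
\begin{enumerate}[label=\arabic*.]
\item Red step: if $(a)$ holds, add $v$ to $A$, and intersect both $X$ and $Y$ with $N_R(v)$.
\item Blue step: otherwise, add $v$ to $B$, and intersect $X$ with $N_B(v)$.
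\end{enumerate}
\end{alg}

The algorithm stops, since $X$ shrinks in every step. The score stays positive, so $Y$ is never empty, and at all times $(A,Y)$ is a red book and $B$ is a blue clique.

\begin{proof}[Proof of Lemma~\ref{lem:book}]
By continuity and compactness, the triple is also $(p - 2\eps)$-admissible for some $0 < \eps < p/2$. Define the score with $p - 2\eps$ in place of $p$, so that $\Phi(X,Y) \ge \eps |X|^{w\delta} |Y|^\delta$, by~\eqref{eq:uniform}. Run the algorithm starting from $(X,Y)$, and let $(X',T)$ be the final pair. Then
$$2|T|^\delta > \Phi(X',T) \ge e^{-(\rho|A| + w\sigma|B|)\delta} \cdot \eps |X|^{w\delta} |Y|^\delta.$$
Since $|B| \le \omega_B(X)$, the lemma follows with $C = \delta^{-1} \log(2/\eps)$.
\end{proof}

\subsection{Finding admissible triples}

We will check admissibility using two observations. The first reduces it to a pair of numerical inequalities.

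\begin{obs}\label{obs:criterion}
Let $p,\theta,\gamma \in (0,1)$ and $w,\rho,\sigma > 0$. If
\begin{align*}
\rho & > \rho^* := \log \frac{1}{p} + w \bigg( \log \frac{1}{1-\gamma} + \frac{(1-\theta)\gamma}{\theta} \bigg) \qquad \text{and} \\
\sigma & > \sigma^* := \log \frac{1}{\gamma} - (1-\theta)(1-\gamma) + \frac{\kappa(p,\theta)}{w},
\end{align*}
then $(w,\rho,\sigma)$ is $p$-admissible with tilt $\theta$.
\end{obs}

\begin{proof}
Replacing $\rho$ and $\sigma$ by $\rho^*$ and $\sigma^*$ strictly decreases $\varphi(\beta)$, and so
$$\frac{\varphi(\beta)}{w} > \theta(1-\beta) \log \frac{1-\beta}{1-\gamma} + \beta \log \frac{\beta}{\gamma} + (1-\theta)(\gamma - \beta).$$
As $a \log(a/b) \ge a - b$, this is at least $\theta(\gamma - \beta) + (\beta - \gamma) + (1-\theta)(\gamma - \beta) = 0$.
\end{proof}

The second allows us to interpolate between two densities.

\begin{obs}\label{obs:convex}
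For fixed $\rho$, $\sigma$ and $\theta$, the set of pairs $(p,w)$ such that $(w,\rho,\sigma)$ is $p$-admissible with tilt $\theta$ is convex.
\end{obs}

\begin{proof}
The second derivative of $\kappa(p,\theta)$ with respect to $p$ is $\theta^2 p^{-2} \big( p + \theta(1-p) \big)^{-1} > 0$. Hence, for each $\beta$, the quantity $\varphi(\beta)$ is the sum of a concave function of $p$ and a linear function of $w$.
\end{proof}

Table~\ref{tab:triples}, in Appendix~\ref{app:table}, lists $31$ triples that are admissible by Observation~\ref{obs:criterion}. From now on, `row~$i$' always refers to that table.

\section{The Alternation Lemma}\label{sec:alternation}

In this section we turn Lemma~\ref{lem:book} into an inequality that links the two colours. Given a non-empty set of vertices $U$, which will always be clear from the context, define
$$\Psi_R(\rho) = \max_{\emptyset \ne S \subset U} \big( \log |S| - \rho \cdot \omega_R(S) \big) \qquad \text{and} \qquad \Psi_B(\sigma) = \max_{\emptyset \ne S \subset U} \big( \log |S| - \sigma \cdot \omega_B(S) \big).$$
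Choosing $S = U$, we have
\begin{equation}\label{eq:trivial}
\Psi_R(\rho) \ge \log |U| - \rho \cdot \omega_R(U) \qquad \text{and} \qquad \Psi_B(\sigma) \ge \log |U| - \sigma \cdot \omega_B(U).
\end{equation}

\begin{lemma}[The Alternation Lemma]\label{lem:alternation}
If $(w,\rho,\sigma)$ is $p$-admissible, then there exist $\eps > 0$ and $C > 0$ such that the following holds. If every vertex of $U$ has at least $(p - \eps)|U|$ red neighbours in $U$, then
$$\Psi_R(\rho) \ge w \cdot \Psi_B(\sigma) + \log |U| - \rho \cdot \omega_R(U) - C.$$
The same statement holds with the colours exchanged.
\end{lemma}

\begin{proof}
Let $X \subset U$ attain the maximum in the definition of $\Psi_B(\sigma)$. However small $X$ may be, the degree condition gives $d_R(X,U) \ge p - \eps$. Let $(A,T)$ be the red book obtained by applying Lemma~\ref{lem:book} to the pair $(X,U)$. Any red clique in $T$ forms a red clique together with $A$, so $\omega_R(T) \le \omega_R(U) - |A|$, and therefore
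$$\Psi_R(\rho) \ge \log |T| + \rho|A| - \rho \cdot \omega_R(U) \ge w \cdot \Psi_B(\sigma) + \log |U| - \rho \cdot \omega_R(U) - C,$$
as claimed.
\end{proof}

To use the lemma in both colours, we need a nearly regular colouring. Let us say that $U$ is \emph{$(p,\eps)$-balanced} if each of its vertices has at least $(p - \eps)|U|$ red neighbours and at least $(1 - p - \eps)|U|$ blue neighbours in $U$. Results like the following are well known, see Alon, Krivelevich and Sudakov~\cite{AKS}; we include a proof because we need the lower bound on $p$.

\begin{lemma}\label{lem:balanced}
For each $0 < \eps < 1$ there exists $c > 0$ such that every sufficiently large set $S$ contains a $(p,\eps)$-balanced set $U$ with $|U| \ge c|S|$, for some $d_R(S,S) \le p \le 1$.
\end{lemma}

\begin{proof}
Set $\alpha = \eps^2/8$, choose a non-empty set $Z \subset S$ maximising $d_R(Z,Z) + \alpha \log |Z|$, and write $p = d_R(Z,Z)$ and $m = |Z|$. Comparing $Z$ with $S$ shows that $p \ge d_R(S,S)$ and $m \ge e^{-1/\alpha}|S|$, so we may assume that $m \ge 1/\alpha$. If $v \in Z$ has $d$ red neighbours in $Z$, then comparing $Z$ with $Z \setminus \{v\}$ gives
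$$\frac{pm^2 - 2d}{(m-1)^2} \le p + \frac{\alpha}{m-1},$$
and hence $d \ge (p - \alpha)m$. The average red degree in $Z$ is $pm$, so by Markov's inequality at most $2\alpha m/\eps = \eps m/4$ vertices have red degree greater than $(p + \eps/2)m$. Remove these vertices, and let $U$ be the remaining set. For each $v \in U$, the densities $d_R(\{v\},U)$ and $d_R(\{v\},Z)$ differ by at most $\eps/4$, and so $|d_R(\{v\},U) - p| \le 3\eps/4$. Since $1/|U| \le \eps/4$, it follows that $U$ is $(p,\eps)$-balanced.
\end{proof}

We may therefore deal with one density at a time. Say that $L > 0$ \emph{works at $p$} if there exist $\eps > 0$ and $C > 0$ such that, for every $k \in \N$ and in every colouring, each $(p,\eps)$-balanced set $U$ with $\omega_R(U), \omega_B(U) \le k$ satisfies $\log |U| \le Lk + C$.

\begin{lemma}\label{lem:reduction}
If $L$ works at every $p \in [1/2,1]$, then $R(k) = O(e^{Lk})$.
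\end{lemma}

\begin{proof}
Let $\eps(p)$ and $C(p)$ be the constants for $p$. If $|p' - p| < \eps(p)/2$ and $\eps \le \eps(p)/2$, then every $(p',\eps)$-balanced set is $(p,\eps(p))$-balanced. By compactness, we can therefore use the same $\eps$ and $C$ for all $p$ in an open interval containing $[1/2,1]$. Now let $V$ be a large set with no monochromatic $K_k$. By symmetry we may assume that $d_R(V,V) \ge 1/2 - 1/|V|$, and then Lemma~\ref{lem:balanced} gives $\log (c|V|) \le Lk + C$.
\end{proof}

The next lemma is the argument sketched in Section~\ref{sec:outline}. Here and below, $\eps$ is taken to be small enough for each of the finitely many applications of the Alternation Lemma in the proof, and $O(1)$ denotes a quantity that is bounded independently of the colouring and of its clique numbers.

\begin{lemma}\label{lem:cycle}
If $(w_1,L,L)$ is $p$-admissible, $(w_2,L,L)$ is $(1-p)$-admissible, and $w_1w_2 \ge 1$, then $L$ works at $p$.
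\end{lemma}

\begin{proof}
Let $U$ be $(p,\eps)$-balanced with $\omega_R(U),\omega_B(U) \le k$, and set $E = \log |U| - Lk$. We may assume that $E \ge 0$, in which case $\Psi_R(L) \ge 0$, by~\eqref{eq:trivial}. The Alternation Lemma gives
$$\Psi_R(L) \ge w_1 \Psi_B(L) + E - O(1) \qquad \text{and} \qquad \Psi_B(L) \ge w_2 \Psi_R(L) + E - O(1),$$
and hence $(1 + w_1)E \le (1 - w_1w_2) \Psi_R(L) + O(1) \le O(1)$.
\end{proof}

\section{A first improvement on the diagonal}\label{sec:warmup}

We can already improve the bound of~\cite{CFW}, using only rows 1--5. The result of this section is not needed later, but its proof is a simpler model for that of Theorem~\ref{thm:diagonal}.

\begin{theorem}\label{thm:warmup}
If $k \in \N$ is sufficiently large, then $R(k) \le 3.4^k$.
\end{theorem}

\begin{proof}
Set $L = 1.223 < \log 3.4$. By Lemma~\ref{lem:reduction}, it is enough to show that $L$ works at every $p \in [1/2,1]$.

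Suppose first that $p \le 0.572$, and let $w_1$ and $w_2$ be the affine functions of $p$ with
$$w_1(0.5) = w_2(0.5) = 1, \qquad w_1(0.572) = 1.537 \qquad \text{and} \qquad w_2(0.572) = 0.655.$$
By rows 1--4 and Observation~\ref{obs:convex}, the triple $(w_1,L,L)$ is $p$-admissible and $(w_2,L,L)$ is $(1-p)$-admissible. Since $w_1$ is increasing and $w_2$ is decreasing, their product is concave. It is at least $1$ at both endpoints, and hence on the whole interval, so Lemma~\ref{lem:cycle} applies.

Now suppose that $p \ge 0.572$, and let $U$ be $(p,\eps)$-balanced with $\omega_R(U),\omega_B(U) \le k$. By row~5, the Alternation Lemma and~\eqref{eq:trivial},
$$\Psi_R(1.498) \ge 2\log |U| - (1.498 + 0.6942)k - O(1).$$
On the other hand, since $e^{-1.498} + e^{-0.2535} < 1$, it follows from~\eqref{eq:ESz} and the binomial theorem that $\log |S| \le 1.498 \, \omega_R(S) + 0.2535 \, \omega_B(S)$ for every non-empty set $S$. Thus $\Psi_R(1.498) \le 0.2535k$, and so $2\log |U| \le 2.4457k + O(1) \le 2Lk + O(1)$, as required.
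\end{proof}

\section{An improvement away from the diagonal}\label{sec:off}

In order to do better, we need a stronger bound to use in place of~\eqref{eq:ESz}. In this section we prove Theorem~\ref{thm:off}, in the following form.

\begin{theorem}\label{thm:off:sets}
There is a constant $C$ such that, in every colouring, each non-empty set of vertices $S$ satisfies
$$\log |S| \le \min\big\{ 0.344 \, \omega_R(S) + \omega_B(S), \; \omega_R(S) + 0.344 \, \omega_B(S) \big\} + C.$$
\end{theorem}

We will consider a set for which this inequality is closest to failing, and bound its size in two ways: by alternating the colours, and by a single red run. The following numerical lemma says that one of the two bounds is always good enough.

\begin{lemma}\label{lem:off:calc}
Each $p \in [0.632,1]$ lies in one of six intervals $[p_-,p_+]$ with the following property. For all $k,\ell \ge 0$, at least one of the following holds for some triples from rows 6--20:
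\begin{itemize}
\item[$(a)$] $(w,\rho,\sigma)$ is $p_-$-admissible, $(1/w,\sigma,\rho)$ is $(1-p_+)$-admissible, and
$$\rho k + w\sigma\ell \le (1+w)(0.344k + \ell);$$
\item[$(b)$] $(w,1,\sigma)$ is $p_-$-admissible, $w \ge 1$, and
$$k + (0.344 + w\sigma)\ell \le (1+w)(0.344k + \ell).$$
\end{itemize}
\end{lemma}

The lemma is checked in Appendix~\ref{app:table}.

\begin{proof}[Proof of Theorem~\ref{thm:off:sets}]
Fix a colouring, and let $D$ be the least value of $C$ for which the conclusion holds in this colouring. We have to bound $D$ by an absolute constant. Exchanging the colours if necessary, there is a set $S$ with
$$\log |S| = 0.344 \, \omega_R(S) + \omega_B(S) + D,$$
and since $|S| \ge e^D$ we may assume that $S$ is large.

For each $v \in S$ we have $\omega_B(N_B(v) \cap S) \le \omega_B(S) - 1$, and so $|N_B(v) \cap S| \le |S|/e$, by the definition of $D$. It follows that
$$d_R(S,S) \ge 1 - \frac{1}{e} - \frac{1}{|S|} \ge 0.632.$$
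Let $\eps > 0$ be small enough for the Alternation Lemma to apply to each of rows 6--20. By Lemma~\ref{lem:balanced}, there is a $(p,\eps)$-balanced set $U \subset S$, with $p \ge 0.632$, such that
\begin{equation}\label{eq:off:lower}
\log |U| \ge 0.344k + \ell + D - O(1),
\end{equation}
where $k = \omega_R(U)$ and $\ell = \omega_B(U)$. We now apply Lemma~\ref{lem:off:calc}.

If $(a)$ holds, then the Alternation Lemma, applied once in each colour, gives
\begin{align*}
\Psi_R(\rho) & \ge w \cdot \Psi_B(\sigma) + \log |U| - \rho k - O(1) \qquad \text{and} \\
\Psi_B(\sigma) & \ge w^{-1} \cdot \Psi_R(\rho) + \log |U| - \sigma\ell - O(1).
\end{align*}
Adding $w$ times the second inequality to the first, we obtain
$$\log |U| \le \frac{\rho k + w\sigma\ell}{1+w} + O(1) \le 0.344k + \ell + O(1).$$

If $(b)$ holds, then the definition of $D$, the Alternation Lemma and~\eqref{eq:trivial} give
$$0.344\ell + D \ge \Psi_R(1) \ge w \big( \log |U| - \sigma\ell \big) + \log |U| - k - O(1),$$
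and hence
$$\log |U| \le 0.344k + \ell + \frac{D}{1+w} + O(1),$$
where $w \ge 1$. In either case, comparing with~\eqref{eq:off:lower} shows that $D \le O(1)$. Since only finitely many triples were involved, the implicit constant is absolute.
\end{proof}

\section{The proof of Theorem~\ref{thm:diagonal}}\label{sec:final}

We will now repeat the argument of Section~\ref{sec:warmup}, using Theorem~\ref{thm:off:sets} instead of~\eqref{eq:ESz}. There is one additional case. For intermediate densities the alternation does not lead to a contradiction by itself, but it does produce a blue book that is good enough to start a final red run.

\begin{proof}[Proof of Theorem~\ref{thm:diagonal}]
Set $L = 1.1969$, and note that $L < \log 3.31 = 1.19694\ldots$. By Lemma~\ref{lem:reduction}, it is enough to show that $L$ works at every $p \in [1/2,1]$.

\medskip
\noindent \textbf{Case 1:} $0.5 \le p \le 0.522$.
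\medskip

Let $w_1$ and $w_2$ be the affine functions of $p$ with
$$w_1(0.5) = w_2(0.5) = 1, \qquad w_1(0.522) = 1.136 \qquad \text{and} \qquad w_2(0.522) = 0.8805.$$
By rows 21--24 and Observation~\ref{obs:convex}, the triple $(w_1,L,L)$ is $p$-admissible and $(w_2,L,L)$ is $(1-p)$-admissible. The product $w_1w_2$ is concave, and equals $1$ and $1.000248$ at the endpoints, so we are done by Lemma~\ref{lem:cycle}.

\medskip

In the two remaining cases, let $U$ be $(p,\eps)$-balanced with $\omega_R(U),\omega_B(U) \le k$, and assume (as we may) that $E := \log |U| - Lk \ge 0$. By Theorem~\ref{thm:off:sets} we have $\Psi_R(1) \le 0.344k + O(1)$. To prove that $E = O(1)$, it will therefore suffice to show that
\begin{equation}\label{eq:goal}
\Psi_R(1) \ge 0.344k + E - O(1).
\end{equation}

\medskip
\noindent \textbf{Case 2:} $0.522 \le p \le 0.537$.
\medskip

Let $(w_1,w_2,w_3)$ be the affine function of $p$ that takes the values
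$$(0.9448, \, 0.671, \, 0.578) \qquad \text{and} \qquad (1.0224, \, 0.589, \, 0.6488)$$
at $p = 0.522$ and $p = 0.537$, respectively. By rows 25--30 and Observation~\ref{obs:convex}, the triples $(w_1,1.165,1.125)$ and $(w_3,1,1.125)$ are $p$-admissible, and $(w_2,1.125,1.165)$ is $(1-p)$-admissible. Since $\log |U| = Lk + E \ge Lk$, three applications of the Alternation Lemma give
\begin{align}
\Psi_R(1.165) & \ge w_1 \Psi_B(1.125) + 0.0319k - O(1), \label{eq:run1} \\
\Psi_B(1.125) & \ge w_2 \Psi_R(1.165) + 0.0719k - O(1), \label{eq:run2} \\
\Psi_R(1) & \ge w_3 \Psi_B(1.125) + 0.1969k + E - O(1). \label{eq:run3}
\end{align}
Noting that $w_1w_2 < 0.7$, we deduce from~\eqref{eq:run1} and~\eqref{eq:run2} that
$$\Psi_B(1.125) \ge \frac{0.0719 + 0.0319w_2}{1 - w_1w_2} \cdot k - O(1).$$
Since $0.344 - 0.1969 = 0.1471$, the bound~\eqref{eq:goal} will follow from~\eqref{eq:run3} provided that
$$h(p) := w_3 \big( 0.0719 + 0.0319w_2 \big) - 0.1471 \big( 1 - w_1w_2 \big) \ge 0.$$
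Now, $w_1$ and $w_3$ are increasing and $w_2$ is decreasing, so $h$ is a concave quadratic. As $h(0.522) > 8 \cdot 10^{-5}$ and $h(0.537) > 3 \cdot 10^{-4}$, it is positive on the whole interval.

\medskip
\noindent \textbf{Case 3:} $0.537 \le p \le 1$.
\medskip

By~\eqref{eq:trivial}, we have $\Psi_B(0.715) \ge 0.4819k$. Row~31 and the Alternation Lemma therefore give
$$\Psi_R(1) \ge \big( 0.3058 \cdot 0.4819 + 0.1969 \big) k + E - O(1).$$
The coefficient of $k$ is larger than $0.3442$, so~\eqref{eq:goal} holds in this case too.
\end{proof}

We finish with a remark that plays no role in the proof. A numerical search suggests that the infimum of $e^L$ over those $L$ for which $(1,L,L)$ is $1/2$-admissible is about $3.301$. We therefore do not expect that further tuning of the parameters would gain very much.

\appendix

\section{The parameters, and the proof of Lemma~\ref{lem:off:calc}}\label{app:table}

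Each row of Table~\ref{tab:triples} gives exact values of $p$, $w$, $\rho$, $\sigma$, $\theta$ and $\gamma$, followed by the numbers $\rho^*$ and $\sigma^*$ of Observation~\ref{obs:criterion}, correct to within $10^{-5}$. In every row we have $\rho > \rho^*$ and $\sigma > \sigma^*$, and so $(w,\rho,\sigma)$ is $p$-admissible with tilt $\theta$. For example, in row~1,
$$\kappa(0.5,0.65) = 0.825 \log 1.65 + 0.175 \log 0.35 = 0.22942\ldots,$$
and therefore
$$\rho^* = \log 2 + \log \frac{1}{0.7} + \frac{0.35 \cdot 0.3}{0.65} = 1.21136\ldots$$
and
$$\sigma^* = \log \frac{1}{0.3} - 0.35 \cdot 0.7 + \kappa(0.5,0.65) = 1.18839\ldots.$$
Note that whenever we interpolated between two rows, those rows have the same tilt, as required by Observation~\ref{obs:convex}.

\begin{table}[p]
\centering
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{r|l|lll|ll|ll}
row & $p$ & $w$ & $\rho$ & $\sigma$ & $\theta$ & $\gamma$ & $\rho^*$ & $\sigma^*$ \\ \hline\hline
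1 & 0.5 & 1 & 1.223 & 1.223 & 0.65 & 0.3 & 1.21136 & 1.18839 \\
2 & 0.572 & 1.537 & 1.223 & 1.223 & 0.65 & 0.255 & 1.22211 & 1.22266 \\
3 & 0.5 & 1 & 1.223 & 1.223 & 0.45 & 0.22 & 1.21050 & 1.19011 \\
4 & 0.428 & 0.655 & 1.223 & 1.223 & 0.45 & 0.24 & 1.22052 & 1.21471 \\
5 & 0.572 & 1 & 1.498 & 0.6942 & 0.54 & 0.434 & 1.49748 & 0.69402 \\ \hline\hline
6 & 0.632 & 1.84 & 0.9768 & 1.5434 & 0.72 & 0.188 & 0.97658 & 1.54334 \\
7 & 0.345 & 1/1.84 & 1.5434 & 0.9768 & 0.37 & 0.304 & 1.54249 & 0.97646 \\ \hline
8 & 0.655 & 2 & 0.9508 & 1.5843 & 0.73 & 0.1792 & 0.95063 & 1.58417 \\
9 & 0.33 & 1/2 & 1.5843 & 0.9508 & 0.35 & 0.3112 & 1.58404 & 0.95049 \\
10 & 0.655 & 1.082 & 1 & 1.059 & 0.63 & 0.3 & 0.99968 & 1.05871 \\ \hline
11 & 0.67 & 2.2 & 0.971 & 1.5864 & 0.75 & 0.1805 & 0.97078 & 1.58627 \\
12 & 0.318 & 1/2.2 & 1.5864 & 0.971 & 0.34 & 0.3085 & 1.58559 & 0.97068 \\
13 & 0.67 & 1.202 & 1 & 1.093 & 0.65 & 0.29 & 0.99985 & 1.09288 \\ \hline
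14 & 0.682 & 2.3 & 0.9421 & 1.6358 & 0.77 & 0.174 & 0.94194 & 1.63561 \\
15 & 0.306 & 1/2.3 & 1.6358 & 0.9421 & 0.32 & 0.312 & 1.63503 & 0.94106 \\
16 & 0.682 & 1.314 & 1 & 1.1266 & 0.68 & 0.285 & 0.99977 & 1.12649 \\ \hline
17 & 0.694 & 2.5 & 0.9516 & 1.66 & 0.79 & 0.172 & 0.95144 & 1.65813 \\
18 & 0.292 & 1/2.5 & 1.66 & 0.9516 & 0.3 & 0.304 & 1.65970 & 0.95089 \\
19 & 0.694 & 1.474 & 1 & 1.182 & 0.7 & 0.27 & 0.99973 & 1.18109 \\ \hline
20 & 0.708 & 1.907 & 1 & 1.3435 & 0.76 & 0.2355 & 0.99922 & 1.34308 \\ \hline\hline
21 & 0.5 & 1 & 1.1969 & 1.1969 & 0.58 & 0.266 & 1.19501 & 1.19517 \\
22 & 0.522 & 1.136 & 1.1969 & 1.1969 & 0.58 & 0.256 & 1.19661 & 1.19650 \\
23 & 0.5 & 1 & 1.1969 & 1.1969 & 0.52 & 0.243 & 1.19585 & 1.19340 \\
24 & 0.478 & 0.8805 & 1.1969 & 1.1969 & 0.52 & 0.251 & 1.19663 & 1.19670 \\ \hline
25 & 0.522 & 0.9448 & 1.165 & 1.125 & 0.56 & 0.2783 & 1.16482 & 1.12475 \\
26 & 0.537 & 1.0224 & 1.165 & 1.125 & 0.56 & 0.272 & 1.16482 & 1.12487 \\
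27 & 0.478 & 0.671 & 1.125 & 1.165 & 0.46 & 0.2481 & 1.12491 & 1.16465 \\
28 & 0.463 & 0.589 & 1.125 & 1.165 & 0.46 & 0.2585 & 1.12492 & 1.16450 \\
29 & 0.522 & 0.578 & 1 & 1.125 & 0.48 & 0.2692 & 0.99992 & 1.12472 \\
30 & 0.537 & 0.6488 & 1 & 1.125 & 0.48 & 0.26 & 0.99986 & 1.12488 \\ \hline
31 & 0.537 & 0.3058 & 1 & 0.715 & 0.35 & 0.395 & 0.99976 & 0.71453
\end{tabular}
\bigskip
\caption{Admissible triples. Rows 1--5 are used in Section~\ref{sec:warmup}, rows 6--20 in Section~\ref{sec:off}, and rows 21--31 in Section~\ref{sec:final}.}
\label{tab:triples}
\end{table}

\begin{proof}[Proof of Lemma~\ref{lem:off:calc}]
For the interval $[0.632,0.655]$, alternative $(a)$ always holds with rows 6 and~7, since
$$0.9768 \le 0.344 \cdot 2.84 \qquad \text{and} \qquad 1.84 \cdot 1.5434 \le 2.84.$$
For the interval $[0.708,1]$, alternative $(b)$ always holds with row~20, since
$$1 \le 0.344 \cdot 2.907 \qquad \text{and} \qquad 0.344 + 1.907 \cdot 1.3435 \le 2.907.$$
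For each of the other four intervals we use three rows, the first two for $(a)$ and the third for $(b)$. After rearranging, the two inequalities in the lemma read as follows.
\begin{center}
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|l|l|l}
$[p_-,p_+]$ & rows & inequality in $(a)$ & inequality in $(b)$ & $\lambda$ \\ \hline
$[0.655,0.67]$ & 8--10 & $0.1686\ell \le 0.0812k$ & $0.283792k \le 0.592162\ell$ & 0.48 \\
$[0.67,0.682]$ & 11--13 & $0.29008\ell \le 0.1298k$ & $0.242512k \le 0.544214\ell$ & 0.446 \\
$[0.682,0.694]$ & 14--16 & $0.46234\ell \le 0.1931k$ & $0.203984k \le 0.4896476\ell$ & 0.417 \\
$[0.694,0.708]$ & 17--19 & $0.65\ell \le 0.2524k$ & $0.148944k \le 0.387732\ell$ & 0.385
\end{tabular}
\end{center}
In each line, the first inequality holds when $\ell \le \lambda k$, and the second when $\ell \ge \lambda k$. The six intervals cover $[0.632,1]$, so this proves the lemma.
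\end{proof}

\end{document}
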